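\documentclass[oneside,reqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{maincor}[main]{Corollary}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[prop]{Definition}
\newtheorem{rmk}[prop]{Remark}
\newcommand{\X}{\mathcal X}
\newcommand{\hO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\C}{\mathbf C}
\newcommand{\Q}{\mathbf Q}
\newcommand{\R}{\mathbf R}
\newcommand{\Z}{\mathbf Z}
\newcommand{\D}{\mathbf D}
\newcommand{\Aff}{\mathbf A^1}
\newcommand{\TT}{\mathbb T}
\newcommand{\cC}{\mathtt C}
\newcommand{\Tf}{\mathtt T_f}
\newcommand{\fX}{\mathfrak X}
\newcommand{\fY}{\mathfrak Y}
\newcommand{\fA}{\mathfrak A}
\newcommand{\fC}{\mathfrak C}
\newcommand{\fM}{\mathfrak M}
\newcommand{\fP}{\mathfrak P}
\newcommand{\fW}{\mathfrak W}
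\DeclareMathOperator{\Coh}{Coh}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\td}{td}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator*{\Res}{Res}

\begin{document}

\title[The crepant resolution conjecture beyond Calabi--Yau]{The stable pair crepant resolution conjecture without the Calabi--Yau condition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the crepant resolution conjecture for stable pair invariants of all projective three-dimensional orbifolds with transverse ADE singularities, with no condition on the canonical class and with arbitrary descendent insertions. The stable pair series of the orbifold and the Bryan--Steinberg series of its resolution are two expansions of one rational function of the exceptional variables. For insertions supported away from the singular locus, we also express the Bryan--Steinberg series as a quotient of stable pair series of the resolution, as conjectured by P\u{a}durariu. The proofs rest on a method for crossing walls when the intermediate moduli stacks have no virtual class.
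\end{abstract}

\maketitle

\section{Introduction}

Stable pair (PT) invariants \cite{PT} count curves on a smooth projective threefold or orbifold by integrating tautological classes over a virtual cycle. The crepant resolution conjecture of Bryan, Cadman, and Young \cite{BCY} compares the sheaf-theoretic curve counts of a Calabi--Yau orbifold with those of a crepant resolution. Beentjes, Calabrese, and Rennemo \cite{BCR} proved it by showing that the PT series of the orbifold and the Bryan--Steinberg (BS) series of the resolution expand the same rational function.

Both series are defined whatever the canonical class, and in general they depend on descendent insertions. We prove the comparison in this generality for transverse ADE singularities. Fano orbifolds and orbifolds of general type are both allowed. There are two obstacles which do not occur in \cite{BCR}.
\begin{enumerate}
\item \emph{The intermediate moduli spaces have no virtual class.} The invariants are no longer weighted Euler characteristics. The wall-crossing formulas for virtual classes \cite{Joy,KM,KLT} need either a Calabi--Yau symmetry or the vanishing of the higher obstructions in $\Ext^3(E,E)=\Hom(E,E\otimes K)^\vee$. Neither is available when $K$ is positive on the singular curve.
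\item \emph{Localisation hides rationality.} We avoid the first obstacle by working on torus-fixed loci. Their individual wall-crossing terms need not be quasi-polynomial in the numerical class. Quasi-polynomiality appears only after the terms have been regrouped and summed over all equivariant structures.
\end{enumerate}

\subsection{Statement of results}
Let $\X$ be a smooth connected Deligne--Mumford stack of dimension $3$, with generically trivial stabilisers and projective coarse space $X$. We assume that $\X$ has \emph{transverse ADE singularities}: each stabiliser fixes a non-zero tangent vector and acts on the tangent space with determinant $1$. The stacky locus $\Sigma$ is then a gerbe over a smooth, possibly disconnected curve $C\subset X$. Its genus, normal bundle and monodromy are arbitrary. Let $f\colon Y\to X$ be the crepant resolution and $\Phi\colon D(Y)\to D(\X)$ the McKay equivalence.

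Write $N_0(\X)\subset N_{\le1}(\X)$ for the groups of numerical classes of sheaves of dimension $0$ and $\le1$, and $\delta$ for the class of a non-stacky point. Under $\Phi$, the group $N_0(\X)$ is spanned by the points and the exceptional curves of $Y$. Splitting it by the Euler characteristic, we write $\C[N_0(\X)]=\C[q^{\pm1},v^{\pm1}]$. Here $t^\alpha$ is the monomial of a class $\alpha$, we put $q=t^\delta$, and $v$ stands for the variables of the exceptional curves. A \emph{multi-regular curve class} is a coset $\beta$ of $N_0(\X)$ in $\Phi(N_{\le1}(Y))$.

Let $\mathbb F$ be a perfect complex on $S\times\X$, and let $\gamma$ be a cohomology class on the inertia stack $I\X$. Integrating $\gamma$ times the degree $2k$ part of the orbifold Chern character of $\mathbb F$ over $I\X$ gives a class $\ch_k(\gamma)\in H^*(S)$. A \emph{descendent insertion} $\varphi$ is a product of such classes. We set
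\[
PT(\X;\varphi)_\beta=\sum_{\alpha\in\beta}t^{\alpha}\int_{[P(\X,\alpha)]^{\mathrm{vir}}}\varphi ,
\]
where $P(\X,\alpha)$ parametrises stable pairs $\hO_\X\to F$ with $[F]=\alpha$, and $\varphi$ is evaluated on the universal sheaf. The series $PT(Y;\varphi)_\beta$ and $BS(Y/X;\varphi)_\beta$ are defined in the same way from PT and BS pairs on $Y$, taking classes and descendents after applying $\Phi$. By Riemann--Roch, these insertions span all the descendents of $Y$. We divide by a fixed monomial to regard each series as a series in $q$ and $v$.

\begin{main}[Crepant resolution conjecture]\label{thmA}
For every multi-regular curve class $\beta$ and every descendent insertion $\varphi$, there exist $g\in\C((q))[v^{\pm1}]$ and a finite product $h$ of binomials $1-t^c$, with $c\in N_0(\X)\setminus\Z\delta$, such that
\[
h\cdot PT(\X;\varphi)_\beta=g=h\cdot BS(Y/X;\varphi)_\beta .
\]
The two series are Laurent expansions of the same element $g/h\in\C((q))(v)$.
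\end{main}

No transformation of the descendents is needed beyond $\Phi$. If either series is rational in all of its variables, then so is the other, and the two functions agree.

We say that $\varphi$ is \emph{supported away from $C$} if it involves only classes $\gamma\in H^*(X)$ with $\gamma|_C=0$, for instance classes of degree $\ge3$. On $Y$ it is then the usual product of descendents of the classes $f^*\gamma$. Let $PT_{\mathrm{exc}}(Y)=PT(Y;1)_0$ be the series of exceptional curves.

\begin{main}\label{thmB}
If $\varphi$ is supported away from $C$, then
\[
PT(Y;\varphi)_\beta=PT_{\mathrm{exc}}(Y)\cdot BS(Y/X;\varphi)_\beta .
\]
\end{main}

For these resolutions and insertions, this is the conjecture of P\u{a}durariu \cite{Pad}. Together the theorems give a formula of the shape predicted in \cite{BCY}.

\begin{maincor}\label{corC}
If $\varphi$ is supported away from $C$, then
\[
PT(\X;\varphi)_\beta=\frac{PT(Y;\varphi)_\beta}{PT_{\mathrm{exc}}(Y)}\qquad\text{in }\C((q))(v).
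\]
If the PT series of $Y$ with insertions $\varphi$ and $1$ are rational in $q$ in each curve class of $Y$, then both sides lie in $\C(q,v)$.
\end{maincor}

With the divisor equation, this covers all primary insertions from $X$. For those, the last hypothesis holds by \cite{Par} when $-K_X$ is nef.

\begin{rmk}
Our results have three limits. The hard Lefschetz condition of \cite{BCR} also permits non-cyclic stabilisers in $SO(3)$, at which singular curves meet; we do not treat these. We do not prove rationality in $q$ in general. Finally, we work with pairs throughout and make no claim about ideal sheaves.
\end{rmk}

\subsection{Outline of proofs}
We degenerate $\X$ to the normal cone of $\Sigma$, and $Y$ along with it. Localisation reduces both theorems to statements about \emph{graded} pairs on the normal bundle $N$ of $\Sigma$ and on its resolution (Section~\ref{sec:deg}).

Graded objects can still have non-zero $\Ext^3$. However, tensoring by $K_N$ raises the grading by $2$. We subtract a large multiple of the mean grading from the slope, so that tensoring by $K_N$ lowers slopes, as it does on a Fano threefold. The semistable stacks are then quasi-smooth (Sections~\ref{sec:cat} and~\ref{sec:mod}), and non-abelian localisation gives a wall-crossing formula (Section~\ref{sec:hall}).

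The modified slope is not invariant under shifts of the grading. In Section~\ref{sec:crc} we refactor the total wall-crossing operator, purely algebraically, according to the ordinary slope. The new factors are invariant under shifts. Summing over shifts adds up the residues at all finite poles, and so replaces them by one residue at infinity. By crepancy this residue is quasi-polynomial, which gives Theorem~\ref{thmA}. For the walls between BS and PT pairs on $Y$ it is a scalar, which gives Theorem~\ref{thmB} (Section~\ref{sec:Y}).

\subsection{Previous work}
In the Calabi--Yau case, Theorem~\ref{thmA} is due to \cite{BCR}, after the toric results of Ross \cite{Ros}, and Theorem~\ref{thmB} is due to Bryan and Steinberg \cite{BS}. Equivariant comparisons for local geometries appear in \cite{Zho2,Liu,KLT}. We adapt from \cite{BCR} the chamber structure, the approach to openness and boundedness, and the passage from quasi-polynomials to re-expansion.

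P\u{a}durariu \cite{Pad} constructed the BS virtual class and proved his conjecture for the contraction of a $(-1,-1)$-curve. His strategy, suggested by Maulik, was also to degenerate, localise, and cross walls on the fixed locus. In that case the local model is Calabi--Yau and the motivic Hall algebra applies.

The Hall algebra of Section~\ref{sec:hall}, its relation to Halpern-Leistner's localisation theorem \cite{HL}, and its comparison with Joyce's Lie bracket \cite{Joy} are due to Karpov and Moreira \cite{KM}. Anderson and Joyce \cite{AJ} use that bracket to prove rationality of descendent series of varieties under a positivity hypothesis. The new ingredients here are the modified slope, the refactorisation, and the sum over shifts.

\subsection{Conventions}
We work over $\C$, and cohomology has complex coefficients. We write $\D=R\mathcal Hom(-,\hO)[2]$. Ordered products have the larger index on the left.

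\section{Preliminaries}

\subsection{The McKay correspondence}
Put $\Psi=\Phi^{-1}$. The following facts \cite{BKR,Cal} are \'etale-local on $X$, so they do not depend on $K_X$. The functor $\Phi$ is linear over $X$, is the identity over $X\setminus C$, and sends $\hO_Y$ to $\hO_\X$. The functor $\Psi$ preserves vector bundles. The sheaves on $Y$ with $R^1f_*=0$ form a torsion class, and $\Psi(\Coh\X)$ is the corresponding tilt: its objects have $H^0$ in this class, $H^{-1}$ in the right orthogonal, and no other cohomology. Sheaves in the right orthogonal have $f_*=0$.

Let $\Tf$ consist of the sheaves supported on finitely many fibres of $f$ with $R^1f_*=0$. A \emph{BS pair} is a map $s\colon\hO_Y\to F$ with $\dim F\le1$, $\coker s\in\Tf$ and $\Hom(\Tf,F)=0$. The second condition gives $R^1f_*F=0$, so $\Phi F$ is a sheaf. Given this, the third condition says that $\Phi F$ is pure. Indeed, $\Phi(\Tf)$ consists of $0$-dimensional sheaves, and for $0$-dimensional $S$ a map $\Psi S\to F$ factors through $H^0(\Psi S)\in\Tf$. Since $K_Y$ is trivial near each fibre, Serre duality gives
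\begin{equation}\label{eq:ext2}
\Ext^2(Q,\hO_Y)=0\qquad(Q\in\Tf).
\end{equation}

\subsection{Series}
Let $L$ be a real linear function on a lattice. As in \cite{BCR}, a subset is \emph{$L$-bounded} if it has finitely many elements with $L\le x$, for each $x$. The series with $L$-bounded support form a ring, in which $1-t^c$ is a unit if $L(c)\neq0$. Laurent expansions are taken in such rings.

\section{Degeneration to the normal cone}\label{sec:deg}

\subsection{The two families}
Let $\fX$ be the blow-up of $\X\times\Aff$ in $\Sigma\times0$, with projection $p\colon\fX\to\X$. Its central fibre is $\X'\cup_D\bar N$, where $\X'$ is the blow-up of $\X$ in $\Sigma$, $\bar N=\mathbf P(N\oplus\hO)$ and $D=\mathbf P(N)$. The torus $T=\C^*$ acts through $\Aff$, fixing $\X'$ and scaling $N$. Let $\hbar$ be its equivariant parameter.

The stacky locus of $\fX\setminus\X'$ is $\Sigma\times\Aff$. Resolving it crepantly gives a family $\fY$ with general fibre $Y$ and central fibre $\X'\cup_D\bar N_Y$, where $N_Y$ is the resolution of $N$. The functors $\Phi$ and $\Psi$ extend to the families, and they are the identity near $\X'$.

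We record classes on either family in $\Lambda=\Hom(K(\fX),\Z)$, using $\Phi$. This group contains $N_{\le1}(\X)$. Choose a relatively ample line bundle $A$ on the coarse space of $\fX$. Choose also a vector bundle $V$ on $\fX$ whose fibres are multiples of the regular representations; a finite flat cover by a scheme \cite{KV} provides one. For a sheaf $F$ of dimension $\le1$ on a fibre, set
\[
\deg F=\chi(V^\vee\otimes F),\qquad F\cdot A=[F\otimes A]-[F],\qquad l(F)=\deg(F\cdot A).
\]
The Nironi slope is $\nu=\deg/l$. Sheaves for which $l$ and all Harder--Narasimhan (HN) slopes are bounded form a bounded family \cite{Nir}. Our choice of $V$ ensures that $\deg\D F+\deg F$ is bounded in terms of $l(F)$. We fix similar data on $\fY$ for boundedness arguments there.

\subsection{Pairs on expansions}
We use the theory of Li and Wu \cite{LW}, extended to orbifolds in \cite{Zho1,Lin}. An expansion of the central fibre inserts a chain of $\mathbf P^1$-bundles over $D$. A pair on it is \emph{admissible} if it is transverse to the double locus and has finite stabiliser in the torus scaling the inserted components.

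Admissible PT pairs $I=(\hO\to F)$ of a given class form a Deligne--Mumford stack, proper over $\Aff$. It has a perfect obstruction theory governed by $\RHom(I,I)_0$, relative to the smooth stack of expansions. The relative space $P(\X'/D)$ is proper and maps to the Hilbert scheme of points $\Hilb(D)$, whose components are smooth and projective. In both cases only finitely many classes occur when $l$ and $\deg$ are bounded above.

\begin{prop}\label{prop:BS}
Admissible BS pairs of a given class on the expansions of $\fY$ form a Deligne--Mumford stack, proper over $\Aff$, with a relative perfect obstruction theory governed by $\RHom(I,I)_0$.
\end{prop}

For varieties, see \cite{Pad}. We reduce the statement to the one for PT pairs.

\begin{proof}
The BS conditions are open, by the purity criterion. Let $F'\subset F$ be the preimage of the $0$-dimensional part of $\coker s$. Then $(F',s)$ is an admissible PT pair, and every quotient of $F/F'\in\Tf$ has $\chi\ge0$. This bounds first $F'$ and then $F/F'$, so the stack is of finite type.

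\emph{Existence of limits.} Let $R$ be a discrete valuation ring with uniformiser $\pi$, and let $F_\eta$ be a BS pair over its generic point. After a base change, $F'_\eta$ extends to a family $F'_R$ of admissible PT pairs. Consider the coherent sheaves $F'_R\subset G\subset F_\eta$ with generic fibre $F_\eta$, such that $G/F'_R$ has $R^1f_*=0$ and is supported on the exceptional fibres over a finite $R$-scheme.

Such a $G$ exists. The sheaf $F_\eta/F'_\eta$ is a quotient of $\Psi(V')_\eta$ for some vector bundle $V'$. Take the image of $\Psi(V')_R$, and scale the extension class by a power of $\pi$.

If $G\subset G'$ are two such sheaves, then $\Phi G\subset\Phi G'$ are pure of dimension $2$ and differ in finite length. Thus $\Phi G'$ lies in the $S_2$-hull of $\Phi G$, which is coherent. So there is a maximal $G$. Its central fibre has cokernel in $\Tf$. It has no non-zero subsheaf in $\Tf$, since $\pi^{-1}$ times the preimage of such a subsheaf would enlarge $G$.

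\emph{Uniqueness of limits.} Let $F_1,F_2$ be two extensions. In $F_i$, take the preimage of the largest subsheaf of $\coker s$ that is finite over $R$, and pass to its $S_2$-hull along the exceptional locus. This is a family of admissible PT pairs extending $F'_\eta$. Separatedness for PT pairs therefore identifies the two expansions.

Now $Q=(F_1+F_2)/F_1$ is an $R$-torsion quotient of the cokernel of $\hO\to F_2$. If $Q\ne0$, the last non-zero sheaf $\pi^nQ$ lies in $\Tf$ and embeds in $\pi^{-1}F_1/F_1$, which is impossible. By symmetry $F_1=F_2$.

\emph{Obstruction theory.} Let $B$ be the union of the exceptional fibres meeting the support of $\coker s$. Off $B$ we have a PT pair, so there an infinitesimal deformation of $I$ with trivial determinant has a canonical map to $\hO$ \cite[Thm.~2.7]{PT}, \cite{Lin}. This map extends uniquely over $B$ provided $H^i_B(I^\vee)=0$ for $i\le1$.

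To see the vanishing, use the triangle $\hO\to I^\vee\to\D F[-1]$. We have $H^{\le1}_B(\hO)=0$, since $B$ has codimension $2$. If $Q$ is the largest pure quotient of $F$ supported on $B$, then $H^0_B(\D F)=\Ext^2(Q,\hO)=0$ by \eqref{eq:ext2}. Hence deformations of the pair and of the complex agree.

Finally, let $H$ be the trivial or the dualising line bundle. A traceless map $I\to I\otimes H$ vanishes off $B$, as for PT pairs. Its image in the heart $\langle\Coh_{\ge2},\Coh_{\le1}[-1]\rangle$ gives a quotient of $\coker s$ which embeds in $F\otimes H$, so it is zero. By Serre duality $\Ext^i(I,I)_0=0$ for $i\neq1,2$.
\end{proof}

\subsection{The gluing formula}
Let $M$ be $N$ or $N_Y$. A $T$-fixed pair on $\bar M$ which is transverse to $D$ is called \emph{inner}. Its moduli space $P^{\mathrm{in}}$ has a map $\ev$ to $\Hilb(D)$. Put $\TT=\RHom(I,I(-D))[1]$. The virtual tangent class of $P^{\mathrm{in}}$ is $\TT^T+\ev^*T_{\Hilb(D)}$.

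An \emph{inner insertion} is a polynomial in $\hbar$, in classes pulled back by $\ev$, and in the K\"unneth components of the equivariant Chern characters of $\RHom(G,I)$ and $\RHom(I,G)$. Here $G$ is any family of equivariant perfect complexes on $\bar M$ over an auxiliary base. For an inner insertion $\psi$, set
\[
\mathcal I(\psi)=\sum_{\lambda\in\Lambda}t^\lambda\int_{[P^{\mathrm{in}}_\lambda]^{\mathrm{vir}}}\frac{\psi}{e(\TT^{\mathrm{mov}})} .
\]
There are three versions: PT pairs on $N$, BS pairs on $N_Y$, and PT pairs on $N_Y$. We call a coset of $N_0(\X)$ in $\Lambda$ multi-regular if its Euler pairing with every exceptional curve vanishes.

\begin{prop}\label{prop:glue}
Given $\beta$ and $\varphi$, there are finitely many multi-regular cosets $\beta_i$, inner insertions $\psi_i$, and series $O_i\in t^{\lambda_i}\C(\hbar)((q))$ with the following property. For each of the three theories,
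\[
\sum_i\mathcal I(\psi_i)_{\beta_i}\,O_i
\]
has coefficients in $\C[\hbar]$, and at $\hbar=0$ it is the global series of class $\beta$ with insertion $\varphi$. If $\varphi$ is supported away from $C$, the $\psi_i$ are pulled back from $\Hilb(D)$.
\end{prop}

\begin{proof}
Extend the descendents equivariantly to the family by evaluating them on $Rp_*\mathbb F$ or $Rp_*\Phi\mathbb F$. By properness, the global invariant is the constant term of the equivariant integral over the central fibre. We compute this by virtual localisation on the family \cite{GP,CKL}, inserting the equivariant class of $0\in\Aff$.

At a fixed point, admissibility forces $T$ to act trivially on the inserted components. So the fixed locus is $P^{\mathrm{in}}\times_{\Hilb(D)}P(\X'/D)$; in particular $P^{\mathrm{in}}$ is a fixed locus of a proper moduli space on $\bar M$, and is proper. Restriction to the expansion of $\X'$ exhibits $\RHom(I,I)_0[1]$ as an extension of the corresponding complex for $P(\X'/D)$, which has weight zero, by $\TT$.

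As in the proof of the degeneration formula, the fixed virtual class is therefore the Gysin pull-back of the product of the two virtual classes along the diagonal of $\Hilb(D)$. The moving part consists of $\TT^{\mathrm{mov}}$ and the line smoothing the node next to $\bar N$. That line is pulled back from $P(\X'/D)$, up to a character.

Each descendent is the sum of a class on $P(\X'/D)$ and an inner class, computed from $\mathbb F|_{\bar M}(-D)$. The push-forward of the latter to $\X$ is supported on $\Sigma$, so it contributes nothing when $\gamma|_C=0$. A K\"unneth decomposition of the diagonal gives a formula of the stated shape, with $O_i$ independent of the theory.

The bound $l\le l(\beta)$ leaves finitely many components of $\Hilb(D)$, curve classes on $\X'$, and generic classes along $\Sigma$. Hence finitely many inner cosets occur. They are multi-regular, because $\beta$ is and $\X'$ misses the exceptional curves.

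It remains to bound the support of $O_i$. Two of its classes with the same curve class on $\X'$ differ by some $c\in N_0(\X)$ coming from $N_0(\X')$. Let $H=\hO_\fX(\bar N)$. It is trivial on the general fibre, so $c\otimes H=c$. Each stabiliser of $\X'$ acts faithfully on the fibre of $H$, because a finite subgroup of $SL_2$ acts freely on $\C^2\setminus0$. Thus $\sum_{k=1}^nc\otimes H^k\in\Z\delta$ for sufficiently divisible $n$. So $c\in\Q\delta$, and $c\in\Z\delta$ since $\chi(\delta)=1$. Finally, $\deg$ is bounded below on $P(\X'/D)$.
\end{proof}

The inner series factor over the components of $\Sigma$, so from now on we assume that $\Sigma$ is connected. We linearise $A|_{\bar N}$ with weight zero along $\Sigma$.

\section{Categories and pairs}\label{sec:cat}

\subsection{Graded objects}
We call $T$-equivariant sheaves \emph{graded}. On $N$ they are graded modules $F=\bigoplus F_j$ over $\Sym N^\vee$, with $N^\vee$ in degree $1$. The shift $F\langle j\rangle$ raises degrees by $j$. The bundle $K_N$ is pulled back from $C$, with its generator in degree $2$.

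Let $M_0\subset M$ be $\Sigma$ or the exceptional surface. Since $[(M\setminus M_0)/T]=D$, a graded complex on $M$ is pulled back from $D$ away from $M_0$. It thus extends canonically to $\bar M$, and we use the same letter for the extension. We treat two cases together.
\begin{itemize}
\item[(a)] $M=N$, and $\cC$ is the category of graded sheaves supported on $\Sigma$.
\item[(b)] $M=N_Y$, and $\cC$ is the category of graded sheaves supported on finitely many fibres of $M_0\to C$.
\end{itemize}

\begin{defn}
A \emph{graded object} is a graded complex $E$ on $M$ with cohomology in degrees $-1,0$, with $H^0(E)\in\cC$, and with an identification of $H^{-1}(E)$ with an invariant ideal sheaf of codimension $\ge2$. Its \emph{class} $[E]\in\Lambda$ is that of $E\oplus\hO$. Its \emph{graded class} is its numerical class on $[\bar M/T]$.
\end{defn}

Graded objects lie in the heart $\langle\Coh_{\ge2}[1],\Coh_{\le1}\rangle$, in which we take subobjects and quotients. A subobject supported on $M_0$ is a sheaf, as $H^{-1}(E)$ is torsion free. Kernels of surjections onto objects of $\cC$, and quotients by subobjects in $\cC$, are graded objects again.

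There is a largest subobject $E_\cC\in\cC$. Indeed, a subobject in $\cC$ is an extension of a subsheaf of $H^0(E)$ by a subsheaf of $\hO/H^{-1}(E)$, so ascending chains stop.

\subsection{Slopes}
In case (a), fix a bound $l_0$ and consider only classes with $l\le l_0$. The classes $F\cdot A$, for non-zero pure $F\in\cC$, form a finite set $\cR\subset N_0(\X)$. Choose an integer $\kappa>0$ with $2\kappa>(K_X\cdot C)/(A\cdot C)$. For a linear function $L$ with $L(\delta)>0$, put
\[
\zeta(F)=\Bigl(-\frac{L(F\cdot A)}{l(F)},\ \nu(F)-\kappa\,\frac{\sum_j j\,l(F_j)}{l(F)}\Bigr).
\]

In case (b), the additive function $l'(F)=\deg\Phi F-\rk(V)\chi(F)$ vanishes on points. It is positive on exceptional curves, as one sees by evaluating it on $\hO_{\mathbf P^1}(-1)\in\Tf$. Put
\[
\zeta(F)=\Bigl(\frac{\chi(F)}{l'(F)},\ -\frac{\sum_j j\deg(\Phi F)_j}{l'(F)}\Bigr).
\]

In both cases $\zeta=(\zeta_1,\zeta_2)$ is ordered lexicographically, and $\zeta=(\infty,\infty)$ on $0$-dimensional sheaves. HN filtrations exist, because $\cC$ is Noetherian and removing a $0$-dimensional quotient lowers $\zeta$.

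In case (b), a sheaf in $\cC$ lies in $\Tf$ exactly when all of its HN slopes have $\zeta_1\ge0$. Indeed, quotients of objects of $\Tf$ have $\chi\ge0$, and non-zero objects of the right orthogonal have $\chi<0$.

The slopes have been chosen so that
\begin{equation}\label{eq:key}
\zeta(F\otimes K_M)<\zeta(F)
\end{equation}
for every non-zero pure $F\in\cC$ in case (a), and for those in $\Tf$ in case (b).

\begin{defn}
Let $\sigma\in\R^2$, with $\sigma_1=0$ in case (a) and $\sigma_1\ge0$ in case (b). A graded object $E$ is \emph{$\sigma$-semistable} if the HN slopes of $E_\cC$ are $\le\sigma$ and those of $H^0(E)$ are $\ge\sigma$. It is a \emph{$\sigma^-$-pair} if the first inequality is strict, and a \emph{$\sigma^+$-pair} if the second is.
\end{defn}

In case (a), we call $L$ \emph{generic} if it vanishes nowhere on $\cR$. The three notions then agree and do not depend on $\sigma_2$, and we speak of \emph{$L$-pairs}. In case (b), for $s\in[0,\infty]$, an \emph{$s$-pair} is an object whose HN slopes have $\zeta_1<s$ for $E_\cC$ and $\zeta_1\ge s$ for $H^0(E)$.

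\subsection{The geometric chambers}
Let $\omega$ be ample on $Y$, and let $\theta(c)$ be the $\omega$-degree of the curve class of $\Psi c$. Put $L_Y=\theta+\epsilon\deg$, with $\epsilon>0$ small in terms of $l_0$. Part (2) below is the local form of \cite[\S9]{BCR}.

\begin{lem}\label{lem:chambers}
\begin{enumerate}
\item The $\deg$-pairs on $N$ and the $\infty$-pairs on $N_Y$ are the inner PT pairs. The $0$-pairs on $N_Y$ are the inner BS pairs.
\item In a multi-regular coset, $\Psi$ identifies $L_Y$-pairs with inner BS pairs.
\end{enumerate}
\end{lem}

\begin{proof}
(1) In each case $\Ext^2(H^0(E),\hO)=0$. So $H^{-1}(E)\to\hO$ extends to a map $E\to\hO[1]$, and $E=(\hO\to F)$ for a sheaf $F$. Then $\Hom(S,E)=\Hom(S,F)$ for $S\in\cC$, and the definitions match.

(2) Let $\mathtt T\subset\cC$ consist of the $G$ with $H^0(\Psi G)\in\Tf$, and let $\mathtt F\subset\cC$ consist of the pure $G$ for which $\Psi G$ is a sheaf. Restrict to the fibre over a general point of $C$. We find that non-zero pure quotients $Q$ of objects of $\mathtt T$ have $\theta(Q\cdot A)<0$, and that subsheaves $S$ of objects of $\mathtt F$ have $\theta(S\cdot A)\ge0$.

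Given $G\in\cC$, divide first by $\Phi(H^{-1}(\Psi G)[1])$ and then by the $0$-dimensional torsion. The quotient lies in $\mathtt F$ and the kernel in $\mathtt T$. So $(\mathtt T,\mathtt F)$ is the torsion pair defined by $L_Y$.

If $(\hO\to F)$ is a BS pair, its image $E$ under $\Phi$ has $E_\cC\subset\Phi F$ and $H^0(\Psi H^0(E))=\coker s$. Hence $E$ is an $L_Y$-pair.

Conversely, let $E$ be an $L_Y$-pair. It is built by extensions from $\hO[1]$ and sheaves. So $\Psi E$ lies in degrees $-1,0$, and the torsion $B$ of $H^{-1}(\Psi E)$ satisfies $\Phi(B[1])\in\mathtt T$. As $\Hom(\mathtt T,E)=0$, we get $B=0$. Moreover $H^0(\Psi E)\in\Tf$.

The determinant of $\Psi E$ is given by an exceptional divisor of degree zero on all exceptional curves. By negative definiteness this divisor is zero. Hence $\Psi E$ is a graded object, and it is a $0$-pair since $\Phi(\Tf\cap\cC)\subset\mathtt T$.
\end{proof}

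\section{Moduli stacks}\label{sec:mod}

Equivariant perfect complexes on $\bar M$ form a locally geometric derived stack \cite{TV,HLP}. It is an open condition that such a complex be extended from $M$: its restriction to $D$ must have weight zero. Let $\fC$ be the open substack of objects of $\cC$.

Let $\fA$ be the stack of graded objects. We define it as an open substack of the fibre product with $\Hilb(D)$ over the stack of complexes on $D$; for openness of the conditions on cohomology sheaves, see \cite[\S4.1]{BCR}. The tangent complex of $\fC$ is $\RHom(F,F)^T[1]$. That of $\fA$ over $\Hilb(D)$ is $\TT^T$, where $\TT=\RHom(E,E(-D))[1]$. Direct sum defines a map $\fC\times\fA\to\fA$.

Let $\fW_\sigma\subset\fC$ parametrise semistable sheaves of slope $\sigma$, together with $0$. Let $\fP^\pm_\sigma\subset\fM_\sigma\subset\fA$ parametrise $\sigma^\pm$-pairs and $\sigma$-semistable objects.

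\subsection{Openness and quasi-smoothness}

\begin{lem}
These substacks are open.
\end{lem}

\begin{proof}
Having no $0$-dimensional subobject is the open condition $H^1(\D E)=0$. When it holds, $\Hom(S,E)=\Hom(H^0(\D E),\D S)$ for pure $S$. So each condition forbids certain pure quotients $Q\in\cC$ of a sheaf $G$ whose formation commutes with base change, namely $H^0(E)$, $H^0(\D E)$ or $F$.

In case (a), a condition on $\zeta_1(Q)$ can be tested on the finite length fibre $G_x$ over a general $x\in C$, by the generic HN filtration. For fixed $x$, the absence of a forbidden quotient of $G_x$ is open, since Quot schemes are proper. It excludes such quotients of $G$, because a pure $Q$ is flat over $C$.

The other forbidden quotients have $\deg Q$ bounded above, locally on the base. In case (a) this uses that only finitely many degrees occur in $G$ generically along $\Sigma$. By Grothendieck's lemma they lie in finitely many proper Quot schemes. The pure part of a limit of forbidden quotients is again forbidden.
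\end{proof}

\begin{prop}\label{prop:qs}
The stacks $\fW_\sigma$ and $\fM_\sigma$ are quasi-smooth.
\end{prop}

\begin{proof}
By Serre duality and the vanishing of negative Ext groups in a heart, only $\Ext^3$ needs attention. For $\fM_\sigma$, we must show that an invariant map $\phi\colon E\to E\otimes K_{\bar M}(D)$ is zero.

The restriction of $\phi$ to $D$ lies in $H^0(K_D)$, which vanishes because $D$ is ruled. By invariance $\phi$ vanishes off $M_0$. Its image $Q$ is thus a sheaf, and a quotient of $H^0(E)$, so its HN slopes are $\ge\sigma$. On the other hand $Q\otimes K_M^{-1}\subset E_\cC$. If $Q\ne0$, then $Q$ is pure, and \eqref{eq:key} gives
\[
\sigma\le\zeta(Q)<\zeta(Q\otimes K_M^{-1})\le\sigma,
\]
a contradiction. The same argument applies to a map $F\to F\otimes K_M$ with $F\in\fW_\sigma$.
\end{proof}

\subsection{Boundedness}
In case (a), let $J\subset\Z$ be finite. We say that $E$ has \emph{degrees in $J$} if $\hO/H^{-1}(E)$ and $H^0(E)$ have no other degrees generically along $\Sigma$. This depends only on the graded class. Pure subobjects and quotients of $E$ in $\cC$ then have all their degrees in $J$. For such sheaves
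\[
|\zeta_2-\nu|\le\kappa_J:=\kappa\max_{j\in J}|j|.
\]

\begin{lem}\label{lem:bound}
Consider case \textup{(a)}.
\begin{enumerate}
\item Let $L$ be generic. The classes of $L$-pairs lie in finitely many translates of the monoid generated by $\delta$ and the elements of $\pm\cR$ on which $L$ is positive. The $L$-pairs with $L([E])\le x$ form a stack of finite type.
\item For any $L$, consider semistable sheaves with $\zeta_1=0$ and degrees in $J$. Then $L([F])$ is bounded below. Those with $L([F])\le x$ and $\zeta_2$ in a bounded interval form a stack of finite type.
\end{enumerate}
\end{lem}

\begin{proof}
(1) On $\bar N$, let $E^+$ be the largest subsheaf of $E$ with Nironi slopes $>0$, and let $E^-$ be the largest quotient sheaf with Nironi slopes $<0$. Let $E^\circ$ be the remaining subquotient.

The objects $E^\circ$ are bounded, by an argument of \cite{Tod} and \cite[\S7]{BCR}. The slopes of $H^0(E^\circ)$ are bounded below, and so is the degree of a curve with $l\le l_0$. Hence $\deg E^\circ$ is bounded below, and the $E^\circ$ of bounded degree form a bounded family. The same reasoning applies to $\D E^\circ$, whose pure quotients are dual to subsheaves of $E^\circ$. This bounds $\deg E^\circ$ above.

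Let $S_1\subset\dots\subset S_r=E^+$ be the Nironi HN filtration, which is $T$-invariant. Write its factors as $G_i\otimes A^{m_i}$ with $0\le\nu(G_i)<1$. The $G_i$ are bounded, and $m_1\ge\dots\ge m_r\ge m_{r+1}:=0$. We have
\[
[E^+]=\sum_i[G_i]+\sum_i(m_i-m_{i+1})\,S_i\cdot A .
\]
Let $S_i'\subset S_i$ be the part supported on $\Sigma$. Then $S_i\cdot A=S_i'\cdot A+n\delta$ with $n\ge0$, and $L(S_i'\cdot A)>0$ unless $S_i'=0$. So $S_i\cdot A$ is a non-zero element of the stated monoid.

Likewise, $[E^-]$ is a bounded class plus a non-negative combination of classes $-Q\cdot A$ with $L(Q\cdot A)<0$. This proves the first claim. A bound on $L([E])$ bounds all the twists, and hence the underlying objects. These have no non-zero endomorphism vanishing off $\Sigma$, so their grading is unique. The graded pairs thus lie in the fixed locus of an algebraic space of finite type.

(2) Tensoring by $A$ preserves $L([F])$ and raises $\zeta_2$ by $1$, so we may suppose that $|\zeta_2|\le b$. Define $F^\pm$ as above, with the thresholds $\pm(b+\kappa_J)$. Semistability forces $L(S_i\cdot A)>0$ for the steps of $F^+$, and $L(Q\cdot A)<0$ for the corresponding quotients of $F^-$. Now argue as before.
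\end{proof}

Suppose that $L$ lies on a \emph{wall}, meaning that the elements of $\cR$ on which it vanishes span one ray. Put $L_\pm=L\pm\epsilon\deg$ with $0<\epsilon\ll1$. These are generic.

\begin{lem}\label{lem:limit}
Fix $J$, $x$ and $s_0$. The objects with degrees in $J$ and $L_+([E])\le x$ which are $(0,s)$-semistable for some $s\ge s_0$ form a stack of finite type. For $s\gg0$ the semistable ones are exactly the $L_+$-pairs. The same holds for $L_-$, with $s\le s_0$ and $s\ll0$.
\end{lem}

\begin{proof}
Let $Q$ be the quotient of $H^0(E)$ formed by its HN factors with $\zeta_1=0$. The kernel of $E\to Q$ is an $L_+$-pair. By Lemma~\ref{lem:bound}, a factor $F$ of $Q$ satisfies
\[
L_+([F])\ge\text{const}+\epsilon\,l(F)(\zeta_2(F)-\kappa_J),\qquad\zeta_2(F)\ge s.
\]
So $L_+$ is bounded below on each piece, and therefore above. This bounds all pieces, and forces $Q=0$ for $s\gg0$. Conversely, $\zeta_2$ is bounded above on the subobjects of a bounded family of $L_+$-pairs. For $L_-$, use the part of $E_\cC$ with $\zeta_1=0$.
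\end{proof}

Case (b) is simpler. If $H^0(E)\in\Tf$ and $E_\cC$ is pure, then $E$ is an extension of a pure sheaf in $\Tf$ by a PT pair. As in Proposition~\ref{prop:BS}, this bounds the underlying objects of a given class. So finitely many values of $s$ matter for each class, and the $s$-pairs of that class form a stack of finite type.

Splitting off the quotient of $H^0(E)$ with $\zeta_1=s$ leaves an $s'$-pair, for $s'$ just above $s$. Hence in each graded class the union of the $\fM_{(s,u)}$ over all $u$ is of finite type. For $u\ll0$ we recover the $s$-pairs, and for $u\gg0$ the $s'$-pairs.

In both cases, each graded class of $\fW_\sigma$ is open and of finite type in the stack of objects of an abelian category. It therefore has a separated good moduli space \cite[Thm.~7.23]{AHLH}. This space is proper by Langton's algorithm \cite[Thm.~2.B.1]{HuL}, run with graded subsheaves, first for $\zeta_1$ and then for $\zeta_2$.

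\section{Hall algebras and wall-crossing}\label{sec:hall}

We follow \cite{KM}. We include the arguments because our stack $\fA$ carries a boundary condition, and because we have not shown that the spaces $\fP^\pm_\sigma$ are proper.

\subsection{The Hall algebra}
A \emph{functional} on $\fA$ is a system of $K(B)$-linear maps $K(\fA\times B)\to K(B)_\Q$, natural in the derived stack $B$ and factoring through a finite type open substack of $\fA$. Here $K$ is the Grothendieck group of perfect complexes. Functionals on $\fC$ are defined likewise, and are required to kill classes of non-zero weight for the scalar automorphisms. We allow infinite sums which are finite in each graded class.

An open substack defines a functional by push-forward, provided that the push-forwards are perfect. We then call it \emph{finite}. Quasi-smooth stacks with proper good moduli spaces are finite \cite[Thm.~3.11]{KM}. Write $W_\sigma$ for the functional of $\fW_\sigma$.

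For objects $F,G$, at least one of them in $\cC$, put $N_{FG}=\RHom(F,G)^T[1]$ and
\[
\Gamma(F,G)=\Sym N_{GF}^\vee\otimes\Sym N_{FG}\otimes\det N_{FG}\,[-\rk N_{FG}].
\]
This is the expansion of $1/\Lambda_{-1}(N_{FG}\oplus N_{GF})^\vee$ in increasing weight of $G$ relative to $F$. Define
\[
(a*b)(g)=(a\boxtimes b)\bigl(g(F\oplus G)\otimes\Gamma(F,G)\bigr).
\]
Only finitely many terms have weight zero, so this makes sense. As $\Gamma$ is multiplicative in each argument, $*$ is associative. Functionals on $\fC$ form an algebra, and those on $\fA$ form a bimodule over it.

We use the virtual non-abelian localisation theorem \cite[Thm.~5.1]{HL}; see \cite[Thm.~5.6, Rmk.~5.7]{KM} for the general and relative forms. Take a closed $\Theta$-stratum in a quasi-smooth stack of finite type. On its centre, let $N$ be the normal complex of the stratum and $N'$ the moving part of the tangent complex of the stratum. Then the cohomology of a perfect complex $g$ with supports in the stratum has a finite filtration. Its associated graded is the cohomology on the centre of
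\[
g\otimes\Sym N'^\vee\otimes\Sym N\otimes\det N[-\rk N].
\]

\begin{prop}\label{prop:wc}
The stack $\fP^+_\sigma$ is finite in every graded class if and only if $\fP^-_\sigma$ is. Their functionals then satisfy
\[
Z^+_\sigma=W_\sigma*Z^-_\sigma*W_\sigma^{-1}=\exp(\ad\log W_\sigma)\,Z^-_\sigma .
\]
\end{prop}

\begin{proof}
Each $E\in\fM_\sigma$ has a largest quotient $F\in\fW_\sigma$, and the kernel $E_0$ is a $\sigma^+$-pair. Stratify by the graded class $w$ of $F$, ordered by $l(w)$ or $l'(w)$.

A quotient of $H^0(E)$ of class $w$ is automatically semistable. So, once the higher strata are removed, the stratum of $w$ is the image of the relative Quot scheme of $H^0(E)$. That scheme is proper, and it is injective and unramified because $\Hom(E_0,F)=0$. It is a union of components of the stack of filtered objects. Hence it is a closed $\Theta$-stratum, with centre in $\fP^+_\sigma\times\fW_\sigma$, and with $N=N_{E_0F}$ and $N'=N_{FE_0}$.

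Quotients of $H^0(\D E)$ give a second stratification in the same way, by the largest subobject in $\fW_\sigma$. Its centres lie in $\fW_\sigma\times\fP^-_\sigma$.

If $\fP^+_\sigma$ is finite, the first stratification shows that $\fM_\sigma$ is finite, with functional $Z^+_\sigma*W_\sigma$. The centres of the second involve only smaller classes of $\fP^-_\sigma$. By induction its open stratum is finite too, and the functional of $\fM_\sigma$ equals $W_\sigma*Z^-_\sigma$. The converse is symmetric.
\end{proof}

\subsection{The no-poles theorem}
A functional $a$ is \emph{homological} if there is a homology class $[a]$ with
\[
\ch a(g)=\int_{[a]}\ch(g)\td\quad\text{in }H^*(B)
\]
for all $B$ and $g$. Here $\td$ is the Todd class of the tangent complex, and on $\fC$ we test only $g$ of weight zero. By virtual Riemann--Roch \cite{Kha}, a proper quasi-smooth algebraic space gives a homological functional, represented by its virtual class.

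Write $F^u$ for the twist of $F$ by a formal line bundle with first Chern class $u$.

\begin{lem}\label{lem:bracket}
If $a$ on $\fC$ and $Z$ on $\fA$ or $\fC$ are homological, then so is $[a,Z]=a*Z-Z*a$. It is represented by the class
\[
\xi\longmapsto\Res_{u=0}\int_{[a]\times[Z]}\frac{\xi(F^u\oplus E)}{e(N_{F^uE}\oplus N_{EF^u})}.
\]
\end{lem}

\begin{proof}
Let $z$ record the weight of $F$. The two products take the constant terms of the expansions at $z=\infty$ and $z=0$ of the same expression. After applying $\ch$ and integrating, this expression is, in each cohomological degree, a rational function with poles only at $z=0,1,\infty$. The difference of the constant terms is its residue against $dz/z$ at $z=1$. Put $z=e^u$ and use $\ch\Lambda_{-1}N^\vee=e(N)/\td(N)$. The Todd classes combine to give that of $F^u\oplus E$.
\end{proof}

\begin{prop}\label{prop:nopoles}
The functional $\varepsilon=\log W_\sigma$ is homological in each graded class.
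\end{prop}

\begin{proof}
Fix a graded class $w$. Let $U(F)$ be the space of sections of $F$ twisted by a sufficiently positive generating bundle. It is a vector bundle on the stacks of $w$ and its summands.

Pairs $(F,\xi)$ with $\xi\in U(F)$ give a bimodule as before, in which $U(F)$ plays the role of an additional summand of $N_{GF}$. Let $\mathbf 1$ be evaluation at the zero pair. The pairs for which $\xi$ lies in no proper subobject of $F$ of slope $\sigma$ form a quasi-smooth algebraic space. It is the GIT quotient for $\det U$ over the good moduli space of $\fW_\sigma$, so it is proper. The proof of Proposition~\ref{prop:wc} shows that its functional is $\exp(\ad\varepsilon)\mathbf 1$. By induction on $w$ and the proof of Lemma~\ref{lem:bracket}, $[\varepsilon_w,\mathbf 1]$ is homological.

Let $x_1,\dots,x_n$ be the $K$-theoretic roots of $U^\vee$, and put $y=\sum_j\prod_{i\ne j}(1-x_i)$. Then $y/\Lambda_{-1}U^\vee=\sum_j(1-x_j)^{-1}$, whose two expansions have constant terms $n$ and $0$. So $n\,\varepsilon_w(g)=[\varepsilon_w,\mathbf 1](gy)$ for $g$ of weight zero.
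\end{proof}

The spaces of inner PT pairs are proper. In each class, only finitely many walls separate them from the other pairs, by Section~\ref{sec:mod}. Hence all our stacks of pairs are finite, and their functionals are homological. We write $Z^L$ and $Z^s$ for the functionals of $L$-pairs and $s$-pairs.

\subsection{Summing over shifts}
For a homological functional $Z$ on $\fA$ and an inner insertion $\psi$, set
\[
\langle Z,\psi\rangle=\sum_\lambda t^\lambda\int_{[Z_\lambda]}\frac{\psi}{e(\TT^{\mathrm{mov}})} .
\]
This does not depend on the representative $[Z]$. Indeed, the integrand is built from K\"unneth components of Chern characters, and these are separated by Adams operations. For the pairs of Lemma~\ref{lem:chambers} we recover $\mathcal I(\psi)$. On $\fC$ we use the same notation, with $\RHom(F,F)[1]$ in place of $\TT$ and a chosen representative.

For a functional $a$ on $\fC$, put $a^\sharp=\sum_{j\in\Z}a\langle j\rangle$. Using $T$-equivariant Euler classes, put
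\[
\Theta(F,G)=e(\RHom(F,G))\,e(\RHom(G,F)).
\]

\begin{prop}\label{prop:shift}
Let $a$ and $Z$ be homological, with finitely many graded classes. Then $[a^\sharp,Z]$ has finitely many graded classes. The series $\langle[a^\sharp,Z],\psi\rangle$ is the coefficient of $u^{-1}$ in the expansion at $u=\infty$ of
\[
\rho(u)=\bigl\langle a\boxtimes Z,\ \psi(F^u\oplus E)\,\Theta(F^u,E)\bigr\rangle .
\]
\end{prop}

\begin{proof}
For $|j|\gg0$ there are no invariant Ext groups between $F\langle j\rangle$ and $E$, so $[a\langle j\rangle,Z]=0$.

Apply Lemma~\ref{lem:bracket} to $\xi=\psi/e(\TT^{\mathrm{mov}})$. The cross terms of $\TT^{\mathrm{mov}}$, together with the fixed parts in that lemma, make up $\Theta$. So $\langle[a,Z],\psi\rangle=\Res_{u=0}\rho$. Shifting $F$ by $j$ translates $u$ by $j$ times the weight of degree $1$, which is $\pm\hbar$. Since $\rho$ is rational with all its poles in $\Z\hbar$, the sum over $j$ is the sum of all its finite residues.
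\end{proof}

We need one more observation. In case (b), the degrees of a sheaf $F\in\fW_\sigma$ mean those of $\Phi F$.

\begin{lem}\label{lem:gap}
Let $J=J'\sqcup J''$, with $|j'-j''|>2$ for all $j'\in J'$ and $j''\in J''$. Functionals with degrees in $J'$ commute with those with degrees in $J''$. The part of $W_\sigma$ with degrees in $J$ is the product of its parts with degrees in $J'$ and $J''$.
\end{lem}

\begin{proof}
By the Koszul resolution of $\Sigma\subset N$, invariant Ext groups from degree $j'$ to degree $j''$ vanish unless $0\le j''-j'\le2$. So the stacks split as products and $\Gamma=1$.
\end{proof}

\section{The crepant resolution conjecture}\label{sec:crc}

We work in case (a), with $L$ on a wall. Let $c$ be a common positive multiple of the elements of $\cR$ on which $L$ vanishes. Since $L(\delta)>0$, the class $c$ is not a multiple of $\delta$.

\subsection{Refactoring the wall}

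\begin{prop}\label{prop:refactor}
There are homological functionals $\eta_\nu=\sum_wa_w^\sharp$ on $\fC$, for $\nu\in\frac1{l_0!}\Z$, with the following properties.
\begin{enumerate}
\item The sum runs over an $L$-bounded set of classes $w$ of Nironi slope $\nu$, with $w\cdot A\in\cR$ and $L(w\cdot A)=0$. The function $L$ has a lower bound on these sets which is independent of $\nu$.
\item Each $a_w$ has finitely many graded classes, and $a_{w+w\cdot A}=a_w\otimes A$.
\item Put $R_I=\prod_{\nu\in I}\exp(\ad\eta_\nu)$. For every integer $s$,
\[
\widetilde Z^s:=R_{[s,\infty)}^{-1}\,Z^{L_+}=R_{(-\infty,s)}\,Z^{L_-}.
\]
\end{enumerate}
\end{prop}

\begin{proof}
First restrict to degrees in a finite set $J$. Homological functionals on classes with $0<l\le l_0$ form a nilpotent Lie algebra, which we complete along $L$. For $x<y$, the element
\[
U_{x,y}=\prod_{x\le s<y}W_{(0,s)}
\]
lies in its group, by Proposition~\ref{prop:nopoles} and Lemma~\ref{lem:bound}. By induction on $l$, it factors uniquely as an ordered product $\prod_\nu\exp\eta^{x,y}_\nu$, with $\eta^{x,y}_\nu$ supported in Nironi slope $\nu$.

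Lowering $x$ multiplies $U_{x,y}$ on the right by an element of slopes $<x+\kappa_J$. Raising $y$ multiplies it on the left by one of slopes $\ge y-\kappa_J$. Elements with slopes in an interval form a subgroup. So $\eta_\nu:=\eta^{x,y}_\nu$ is independent of $x$ and $y$, as long as $x+\kappa_J\le\nu<y-\kappa_J$. By uniqueness, these elements are compatible as $J$ grows.

Shifting and tensoring by $A$ are automorphisms of the Hall algebra. They send $W_{(0,s)}$ to $W_{(0,s-\kappa)}$ and $W_{(0,s+1)}$ respectively. By uniqueness again, $\eta_\nu$ is invariant under shifts, and $\eta_{\nu+1}=\eta_\nu\otimes A$.

In the situation of Lemma~\ref{lem:gap}, $U_{x,y}$ is a product of two commuting elements, so $\eta_\nu$ has no terms mixing $J'$ and $J''$. Thus consecutive degrees in a graded class of $\eta_\nu$ differ by at most $2$, and there are at most $l_0$ of them. Let $a_w$ be the part of class $w$ whose lowest degree is $0$. It is computed with $J=\{0,\dots,2l_0\}$ from finitely many $W_{(0,s)}$. Hence (1) and (2) follow from Lemma~\ref{lem:bound}.

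For (3), the two sides are well defined, and they are $L_+$-bounded and $L_-$-bounded respectively. By Proposition~\ref{prop:shift} they have finitely many graded classes over each class. We compare them in degrees $J$.

Write $Z_x=Z^-_{(0,x)}$. Proposition~\ref{prop:wc} gives $Z_y=\Ad(U_{x,y})Z_x$. Factor
\[
U_{x,y}=H_y*\prod_{x+\kappa_J\le\nu<y-\kappa_J}\exp\eta_\nu\ *H_x,
\]
where the slopes of $H_x$ and $H_y$ are within $\kappa_J$ of $x$ and $y$. Then
\[
R_{[s,y-\kappa_J)}^{-1}\Ad(H_y)^{-1}Z_y=R_{[x+\kappa_J,s)}\Ad(H_x)Z_x .
\]
Let $y\to\infty$. By Lemma~\ref{lem:limit}, the $Z_y$ have a common $L_+$-bounded support, and they tend to $Z^{L_+}$ class by class. The minimum of $L_+$ on the support of $H_y-1$ tends to infinity. So the left side tends to $R_{[s,\infty)}^{-1}Z^{L_+}$. In the same way, the right side tends to $R_{(-\infty,s)}Z^{L_-}$ as $x\to-\infty$.
\end{proof}

\subsection{Quasi-polynomiality}

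\begin{lem}\label{lem:poly}
Let $Z$ be the part of some $\widetilde Z^s$ in one class, and let $a_i=a_{w_i}$ for $1\le i\le r$. The coefficient of the monomial
\[
\bigl\langle[(a_r\otimes A^{k_r})^\sharp,[\cdots,[(a_1\otimes A^{k_1})^\sharp,Z]\cdots]],\ \psi\bigr\rangle
\]
is a polynomial in $k\in\Z^r$ on each coset of $(2\Z)^r$. Its degree is bounded in terms of $l_0$ and $\psi$ alone.
\end{lem}

\begin{proof}
Put $G_i=(F_i\otimes A^{k_i})^{u_i}$. The coefficients of $\Theta$ at infinity are again inner insertions, so Proposition~\ref{prop:shift} can be iterated. We must pair $a_1\boxtimes\dots\boxtimes a_r\boxtimes Z$ with the coefficient of $(u_1\cdots u_r)^{-1}$ in
\begin{equation}\label{eq:integrand}
\psi\Bigl(E\oplus\bigoplus_iG_i\Bigr)\prod_i\Theta(G_i,E)\prod_{i>j}\Theta(G_i,G_j),
\end{equation}
expanded for $|u_r|\gg\dots\gg|u_1|\gg|\hbar|$.

The sheaf $F_i$ is filtered by sheaves on $\Sigma$, and $(A-1)^2=0$ in $K(C)$. So in equivariant $K$-theory $F_i\otimes A^k=F_i+kF_i^\circ$, where $F_i^\circ=F_i\otimes(A-1)$. Each descendent in $\psi$ is therefore affine-linear in $k$. The remaining dependence on $k$ is through the factors
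\[
\Theta\bigl((F_i^\circ)^{u_i},E\bigr)^{k_i}\qquad\text{and}\qquad\Theta\bigl((F_i^\circ)^{u_i-u_j},F_j\bigr)^{k_i-k_j}.
\]

The class $F_i^\circ$ is $0$-dimensional, and the stabilisers along $\Sigma$ act trivially on $K_N$. Serre duality gives $\chi(F_i^\circ,G)+\chi(G,F_i^\circ)=0$ for every $G$. Hence
\[
\Theta\bigl((F_i^\circ)^u,G\bigr)=\pm\bigl(1+O(u^{-1})\bigr).
\]
In the $k$th power of this series, the coefficient of $u^{-m}$ is $(\pm1)^k$ times a polynomial of degree $\le m$ in $k$.

The total degree of \eqref{eq:integrand} in the $u_i$ is at most the degree of $\psi$ plus the symmetrised Euler pairings among $E,F_1,\dots,F_r$. These pairings depend only on the classes modulo $N_0(\X)$, for which there are finitely many possibilities. So the total degree has a uniform bound $d$. The terms of total degree $-r$ then have degree in $k$ at most $d+r$ plus the number of factors in $\psi$.
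\end{proof}

\subsection{Crossing the wall}

\begin{prop}\label{prop:cross}
There is an integer $m$, depending only on $l_0$ and $\psi$, such that
\[
(1-t^{2c})^m\,\langle Z^{L_+},\psi\rangle=(1-t^{2c})^m\,\langle Z^{L_-},\psi\rangle .
\]
\end{prop}

\begin{proof}
Let $s<0$, and expand $Z^{L_+}-\widetilde Z^s=(R_{[s,\infty)}-1)\widetilde Z^s$. Each term is an iterated bracket applied to a class $\lambda$ of $\widetilde Z^s$. It involves classes $w_i+k_i\,w_i\cdot A$, for $1\le i\le r$, of non-decreasing slope. Here $1\le r\le l_0$, $s\le\nu(w_i)<s+1$ and $k_i\ge0$.

Group the terms by $\lambda$, by the $w_i$, and by the set of equalities between consecutive slopes. The factorials from the exponentials are constant in each group. In the variables $k_1$ and $k_{i+1}-k_i$, a group is a sum over a translated orthant, of possibly smaller dimension. Each sum $(w_i+\dots+w_r)\cdot A$ lies in $\cR$ and divides $c$.

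By Lemma~\ref{lem:poly}, multiplying a group by $h=(1-t^{2c})^m$ turns it into a finite combination of monomials with exponents
\[
\lambda+w_1+\dots+w_r+xc,\qquad0\le x\le x_0,
\]
where $m$ and $x_0$ are independent of $s$ and of the group.

The second expression for $\widetilde Z^s$ shows that $L_-(\lambda)$ is bounded below, uniformly in $s<0$. Also $L_-(w_i)\ge\text{const}+\epsilon|s|$. So the minimum of $L_-$ on the support of $h\,\langle Z^{L_+}-\widetilde Z^s,\psi\rangle$ tends to infinity as $s\to-\infty$. The same is true of $\widetilde Z^s-Z^{L_-}=(R_{(-\infty,s)}-1)Z^{L_-}$. Hence every coefficient of $h\,\langle Z^{L_+}-Z^{L_-},\psi\rangle$ is zero.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmA}]
Take $l_0=l(\beta)$, and let $\psi$ be one of the insertions in Proposition~\ref{prop:glue}. The hyperplanes defined by $\cR$ cut the half-space $L(\delta)>0$ into finitely many chambers, which are connected through walls. Let $h$ be the product of the corresponding factors from Proposition~\ref{prop:cross}. Then
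\[
g_\psi=h\,\langle Z^L,\psi\rangle
\]
is the same for all generic $L$.

Let $\vartheta$ be a linear function with $\vartheta(\delta)=0$, and choose a generic $L$ close to $\vartheta$. Then $\vartheta\ge0$ on the monoid of Lemma~\ref{lem:bound}, so $\vartheta$ is bounded below on the support of $g_\psi$. Since $\vartheta$ is arbitrary, $g_\psi$ involves finitely many powers of $v$ in each coset. Its support is $L$-bounded, so its coefficients are Laurent series in $q$.

By Lemma~\ref{lem:chambers}, the choices $L=\deg$ and $L=L_Y$ give the inner PT and BS series in each multi-regular coset. Choose $h$ to work for all $\psi_i$ and all components of $\Sigma$. Multiply by the $O_i$, sum, and set $\hbar=0$. This gives the required identity.

The two global series are $\deg$-bounded and $L_Y$-bounded respectively. Both functions are generic, so $h$ is a unit in both rings, and the series are expansions of $g/h$.
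\end{proof}

\section{Recovering the stable pair invariants of the resolution}\label{sec:Y}

We now work in case (b). For $s\ge0$, put
\[
\eta_s=\log\prod_uW_{(s,u)} .
\]
The product is finite in each graded class, and $\eta_s$ is homological. On sheaves with $\zeta_1=s$, a shift lowers $\zeta_2$ by the constant $1+s\rk V$. So $\eta_s$ is invariant under shifts. By Lemma~\ref{lem:gap}, we may write $\eta_s=\sum_wa_w^\sharp$ with each $a_w$ in finitely many graded classes. Proposition~\ref{prop:wc} and the boundedness results of Section~\ref{sec:mod} give
\begin{equation}\label{eq:Y}
Z^\infty=\prod_{s\ge0}\exp(\ad\eta_s)\,Z^0,
\end{equation}
with finitely many terms in each class.

\begin{lem}\label{lem:scalar}
There are scalars $n_w\in\C(\hbar)$ such that
\[
\langle[a_w^\sharp,Z],\ev^*\gamma\rangle=n_wt^w\,\langle Z,\ev^*\gamma\rangle
\]
for every homological $Z$ on $\fA$ with finitely many graded classes and every $\gamma\in H^*(\Hilb(D))$.
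\end{lem}

\begin{proof}
Adding $F$ to $E$ does not change $\ev$. By Proposition~\ref{prop:shift}, we need the coefficient of $u^{-1}$ in $\Theta(F^u,E)$.

Write $E=-\hO+E'$ in equivariant $K$-theory. The Chern character of $F$ starts with $\ch_2$, as $F$ is supported in codimension $2$. The same holds for $E'$, as $\det E$ is trivial. The sheaf $F$ lies in the non-stacky locus of $\bar N_Y$, so ordinary Riemann--Roch applies. It gives $\chi(F,E)=-\chi(E,F)=\chi(F)$, and so
\[
\Theta(F^u,E)=(-1)^{\chi(F)}\Bigl(1+\frac{c_1\RHom(E,F)-c_1\RHom(F,E)}{u}+\cdots\Bigr).
\]
The class $E'$ contributes the push-forward of $\ch_2(E')\ch_2(F)$ to each of the two first Chern classes, and these contributions cancel. The coefficient of $u^{-1}$ is thus a class on $\fC$ alone. Pairing it with $a_w$ gives $n_w$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmB}]
By \eqref{eq:Y} and Lemmas~\ref{lem:chambers} and~\ref{lem:scalar}, the inner PT series of $N_Y$ with insertion $\ev^*\gamma$ is
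\[
S=\exp\sum_wn_wt^w
\]
times the inner BS series. The factor $S$ does not depend on $\gamma$ or on the coset. So the equivariant series of Proposition~\ref{prop:glue} differ by the factor $S$ whenever $\varphi$ is supported away from $C$.

Take $\beta=0$ and $\varphi=1$. A BS pair of this class has $F\in\Tf$, so $F=0$, and the BS series is $1$. Hence $S$ has coefficients in $\C[\hbar]$, and its value at $\hbar=0$ is $PT_{\mathrm{exc}}(Y)$. Setting $\hbar=0$ for general $\beta$ and $\varphi$ proves the theorem.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{corC}]
The equality follows from the two theorems. The series $g=h\cdot PT(Y;\varphi)_\beta/PT_{\mathrm{exc}}(Y)$ involves finitely many powers of $v$. The coefficient of each is a polynomial in $q^{\pm1}$ and in finitely many PT series of $Y$ in fixed curve classes. Under the hypothesis, it is rational in $q$.
\end{proof}

\end{document}
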